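\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\vp}{\varphi}
\newcommand{\ts}{\tilde\sigma}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\LG}{L^2(\Gamma\backslash G,\varphi)}
\newcommand{\ext}{\mathit{ext}}
\newcommand{\res}{\mathit{res}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\vol}{vol}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ddd}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{kor}[prop]{Corollary}
\newtheorem{fact}[prop]{Fact}

\title{The Spectrum of Arbitrary Kleinian Manifolds}
\author{Claude}
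\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Let $X=G/K$ be the symmetric space of a connected linear simple Lie group $G$ of real rank one. A discrete subgroup $\Gamma\subset G$ divides the boundary $\partial X$ into the limit set $\Lambda$ and the domain of discontinuity $\Omega$. In this paper we assume only that
$$\Omega\neq\emptyset .$$
Thus $\Gamma$ may be geometrically infinite or infinitely generated, it may have torsion, $\Lambda$ may have positive measure, and $X$ may be the Cayley plane. We put $Y:=\Gamma\backslash X$ and $B:=\Gamma\backslash\Omega$. For a finite-dimensional unitary representation $(\vp,V_\vp)$ of $\Gamma$ we determine the Plancherel decomposition of
$$\LG=\{f:G\to V_\vp\mid f(\gamma g)=\vp(\gamma)f(g)\ \ \forall\gamma\in\Gamma,\ \ |f|\in L^2(\Gamma\backslash G)\}.$$

Bunke and Olbrich \cite[Thm.~11.1]{BO} solved this problem for torsion-free convex-cocompact groups, with a restriction on the critical exponent $\delta_\Gamma$ in the case of the Cayley plane. As they do, we shift the critical exponent by $\rho$, so that $\delta_\Gamma\le\rho$. Our main result, Theorem \ref{main}, establishes their decomposition
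$$\LG=\LG_{ac}\oplus\LG_{cusp}\oplus\LG_{\mathrm{res}}\oplus\LG_U$$
for every $\Gamma$ with $\Omega\ne\emptyset$. The summands have the following description.

The first one is an integral of unitary principal series representations against Harish-Chandra's Plancherel measure. The Eisenstein series attached to $B$ extend holomorphically to $\{\Ree\lambda>0\}\setminus(0,\delta_\Gamma]$ and have boundary values almost everywhere on the imaginary axis (Theorem \ref{cont}). There the scattering matrix $S$ is a contraction of $L^2$-spaces over $B$. In general it is not unitary, and the Eisenstein series at $\lambda=i\mu$, $\mu>0$, are not complete. We show that they become complete when those at $-i\mu$ are added, and that the Gram matrix of the two families is
\begin{equation}\label{gram}
\begin{pmatrix}1&S^*\\ S&1\end{pmatrix}.
\end{equation}
No further data from cusps or degenerate ends are needed. If $\Lambda$ is porous and not a single point, then $S$ is unitary and one family suffices, exactly as in \cite{BO} (Theorem \ref{por}). This applies, for instance, to all subgroups of convex-cocompact, non-cocompact groups.

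The second summand consists of discrete series representations. If $\Gamma$ meets the centre of $G$ trivially, then each of them occurs with infinite multiplicity, and the first two summands together are equivalent to $L^2(G)$. The third summand is an integral of non-tempered representations, which need not be discrete. It is given by the jump of the Eisenstein series across $(0,\delta_\Gamma]$, which replaces their residues. The last summand is a Hilbert sum of representations with integral infinitesimal character. As in \cite{BO}, it comes from ``stable'' invariant distributions on the limit set.

The closest earlier results known to us concern
\begin{itemize}
\item functions on surfaces (Patterson \cite{Pa}) and on geometrically finite real hyperbolic manifolds (Lax--Phillips \cite{LP}, Perry \cite{Pe}, Guillarmou--Mazzeo \cite{GM}),
\item the finer structure of the discrete spectrum for convex-cocompact groups (Olbrich \cite{Ol}, Becker \cite{Bec}),
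\item the meromorphic continuation of Eisenstein series for geometrically finite subgroups of the classical groups with regular cusps (Bunke--Olbrich \cite{BO2}),
\item for real hyperbolic manifolds which need not be geometrically finite, the absence of embedded eigenvalues (Mazzeo \cite{Ma}) and $L^2$-cohomology in dimension three (Lott \cite{Lo}).
\end{itemize}
The known continuations of Eisenstein series rest on Fredholm theory, hence on some compactness of the convex core. This is not available here, and we reverse the usual order of the argument. We first compute scalar products and then deduce the continuation.

The starting point is that a wave packet on $G$ with a Paley--Wiener weight is supported in a union of horoballs. If these are based in a compact subset of $\Omega$, then its sum over $\Gamma$ is square integrable, whatever $\delta_\Gamma$ is. In Section \ref{wave} we compute the abstract Fourier transform of this sum exactly and let the horoballs shrink. This determines the Plancherel measure on the principal series. In Section \ref{contsec} a Laplace transform of the same packets represents the Eisenstein series as a Cauchy integral. Sections \ref{limit} and \ref{disc} treat porous limit sets and the discrete spectrum, and Section \ref{final} assembles the Plancherel theorem.

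Several ideas are borrowed. Our packets are a version of the outgoing waves of Lax and Phillips \cite{LP} and of pseudo-Eisenstein series. Integrals over horospheres based in $\Omega$ were studied by Becker \cite{Bec}. The use of the abstract Plancherel theorem follows Bernstein \cite{Be} and \cite{BO}, and the averaging in Proposition \ref{scalar} is modelled on the construction of Bernstein morphisms in \cite{SV}. Completeness rests on a unique continuation lemma from \cite{BO} which goes back to van den Ban and Schlichtkrull \cite{BS}. The matrix (\ref{gram}) is familiar from Pavlov's model of a dissipative operator \cite{Pav}. Section \ref{limit} uses an inequality of Lasota--Yorke type \cite{LY}. Porosity and unique continuation were combined, for a different purpose, by Bourgain and Dyatlov \cite{BD}.

\section{Geometric preparations}

We fix an Iwasawa decomposition $G=KAN$, $g=\kappa(g)a(g)n(g)$, and put $M:=Z_K(A)$, $P:=MAN$ and $o:=eK$. Then $\partial X=G/P=K/M$, and we write $\bar X:=X\cup\partial X$. Let $w\in K$ represent the non-trivial Weyl group element. We scale the metric so that the short root has length one. The curvature is then at most $-1$. We write $A=\{a_t\}$, where $t\mapsto a_to$ has unit speed and tends to $eP$, and identify $\mathfrak a_\C^*$ with $\C$. As usual $\rho>0$ is the half sum of the positive roots. Put
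$$|g|:=d(o,go),\qquad b(g,k):=-\log a(g^{-1}k).$$
Thus $b(kna_tk',k)=t$, and $\{go\mid b(g,k)\ge t\}$ is a horoball based at $kM$. The exponent $\delta_\Gamma$ is the infimum of all real $s$ with $\sum_{\gamma\in\Gamma}e^{-(s+\rho)|\gamma|}<\infty$.

Compact groups have mass one. We normalize $dn$ so that $\int_Kf(k)\,dk=\int_Nf(nw)\,dn$ whenever $f(gman)=a^{-2\rho}f(g)$. On $G$ we use $dg=e^{-2\rho t}dn\,dt\,dk$, where $g=na_tk$. The letter $C$ denotes constants which may change from line to line.

The group $\Gamma$ acts properly on $X\cup\Omega$, see \cite{Bow}. We call a set $E\subset G$ \emph{proper} if $Eo$ is relatively compact in $X\cup\Omega$. Such a set meets only finitely many of its $\Gamma$-translates. Therefore the push-down
$$F^\Gamma(g):=\sum_{\gamma\in\Gamma}(\gamma F)(g),\qquad (\gamma F)(g):=\vp(\gamma)F(\gamma^{-1}g),$$
is a bounded map from $L^2(E,V_\vp)$ to $\LG$.

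\begin{lem}\label{horo}
Let $Q\subset\partial X$ be compact, and put $Q[t]:=\{g\mid b(g,k)\ge t\mbox{ for some }kM\in Q\}$. The set $Q[t]o\cup Q$ is compact, and for large $t$ it lies in any given neighbourhood of $Q$ in $\bar X$. If $Q\subset\Omega$, then $Q[t]$ is proper, and $b(\gamma,k)\le C-|\gamma|$ for all $\gamma\in\Gamma$, $kM\in Q$.
\end{lem}
\begin{proof}
We have $b(g,k)\le|g|$, and $|g|+b(g,k)$ is twice the Gromov product of $go$ and $kM$ at $o$. This product is large if and only if $go$ is close to $kM$ in $\bar X$. For the last assertion note that $\Gamma o$ accumulates only at $\Lambda$.
\end{proof}

We measure distances in $\partial X$ by the angle at $o$.

\begin{ddd}
The limit set is called porous if there is $r>0$ such that each of the sets $g\Omega$, $g\in G$, contains a ball of radius $4r$.
\end{ddd}

If $\Lambda$ has at least two points, let $X_\Lambda\subset X$ be its closed convex hull. We use the following standard facts (see \cite[Sec.~2]{Bow}). The hull lies within a bounded distance of the union of the geodesics with both ends in $\Lambda$. The nearest point projection extends to a continuous proper map $\Pi:X\cup\Omega\to X_\Lambda$, where $\Pi(kM)$ maximizes $b(\cdot,k)$ on $X_\Lambda$. The local Lipschitz constant of $\Pi$ at $x\in X$ is at most $2e^{-d(x,X_\Lambda)}$. For $x\notin X_\Lambda$ the angle at $\Pi(x)$ between $x$ and any point of $\Lambda$ is at least $\pi/2$.

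In particular, $g^{-1}\Omega$ contains a hemisphere if $go\notin X_\Lambda$. Hence $\Lambda$ is porous if $\Gamma$ acts cocompactly on $X_\Lambda$. Porosity passes to subgroups.

\section{Analytic preparations}

The results of this section do not involve $\Gamma$. For $\sigma\in\hat M$ and $\lambda\in\C$ the principal series representation $\pi^{\sigma,\lambda}$ acts by left translation on functions with $f(gman)=a^{\lambda-\rho}\sigma(m)^{-1}f(g)$. By restriction to $K$ we realize it on the spaces $H^\sigma_K\subset H^\sigma_\infty\subset H^\sigma\subset H^\sigma_{-\infty}$ of $K$-finite, smooth, square integrable and distribution sections of $K\times_MV_\sigma$. We write $\ts$ for the dual and $\sigma^w$ for the Weyl conjugate of $\sigma$, and we put $\varepsilon_\sigma:=1$ if $\sigma^w\cong\sigma$ and $\varepsilon_\sigma:=0$ otherwise. Angular brackets denote bilinear pairings, and round brackets denote pairings which are conjugate linear in the second variable.

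For $\phi\in H^\sigma_{-\infty}\otimes V_\vp$ and $v\in H^{\ts}_\infty$ we have the $V_\vp$-valued matrix coefficient
\begin{equation}\label{mc}
c^\lambda_{\phi,v}(g):=\langle\phi,\pi^{\ts,-\lambda}(g)v\rangle=\int_Ke^{(\lambda+\rho)b(g,k)}\langle\phi(k),v(\kappa(g^{-1}k))\rangle\,dk .
\end{equation}

The Knapp--Stein operator from $\pi^{\sigma,\lambda}$ to $\pi^{\sigma^w,-\lambda}$ is $(\hat J_\lambda f)(g)=\int_Nf(gnw)\,dn$ for $\Ree\lambda<0$. We recall its properties from \cite{KS} and \cite[Sec.~5]{BO}. It is meromorphic in $\lambda$ with at most simple poles. Off the diagonal its kernel is smooth and entire in $\lambda$, so $\hat J_\lambda\phi$ is always defined outside $\supp\phi$. If $\varepsilon_\sigma=1$, we extend $\sigma$ to $N_K(A)$, give $\ts$ the dual extension, and include the factor $\sigma(w)$ in $\hat J_\lambda$. Then $\hat J_\lambda$ acts on $H^\sigma_\infty$, it is symmetric for real $\lambda$, and
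\begin{equation}\label{fe}
\hat J_{-\lambda}\hat J_\lambda=p_\sigma(\lambda)^{-1},
\end{equation}
where the meromorphic function $p_\sigma$ has only simple poles and is regular at $0$. For every $\sigma$ there is a continuous family of unitary intertwining operators $J=J_{\sigma,i\mu}$, $\mu\in\R$, which are non-zero multiples of $\hat J_{i\mu}$ for $\mu\ne0$. With $\tilde J:={}^tJ^{-1}$ we have $c^{i\mu}_{\phi,v}=c^{-i\mu}_{J\phi,\tilde Jv}$.

If $kM\notin\supp\phi$, then for $t\to\infty$
\begin{equation}\label{asy}
c^\lambda_{\phi,v}(ka_t)=e^{-(\lambda+\rho)t}\int_N\langle\phi(knw),v(a_{-t}na_tw)\rangle\,dn
=e^{-(\lambda+\rho)t}\big(\langle\hat J_\lambda\phi(k),v^w\rangle+O(e^{-t})\big).
\end{equation}
Here $v^w$ is $v(w)$ if $\varepsilon_\sigma=0$ and $\ts(w)v(w)$ otherwise. The distribution under the integral has compact support, and the expansion can be differentiated in $t$. The integral also shows that for disjoint compact sets $Q\subset\partial X$ and $Q'\subset\bar X$
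\begin{equation}\label{est}
|c^\lambda_{\phi,v}(g)|\le C\|\phi\|\,e^{-(\Ree\lambda+\rho)|g|}\qquad\mbox{if }\supp\phi\subset Q,\ go\in Q' .
\end{equation}
This holds locally uniformly in $\lambda$, and $\|\phi\|$ may be any fixed Sobolev norm or the dual of any $C^l$-norm.

\begin{fact}[{\cite[Lemma 6.7]{BO}}]\label{uc}
There is a discrete set $I_\sigma\subset\R$, consisting of parameters for which $\pi^{\sigma,\lambda}$ has integral infinitesimal character, with the following property. Let $\Ree\lambda\ge0$, and assume that $\lambda\notin I_\sigma$ or $\sigma=1$. If $\phi\in H^\sigma_{-\infty}$ and $\hat J_\lambda\phi$ vanish on the same non-empty open set, then $\phi=0$.
\end{fact}

The unitary dual $\hat G$ consists of the following representations (see \cite{Kn}, \cite[Sec.~9]{BO}). First, there is the discrete series. Second, there are the irreducible representations $\pi^{\ts,-i\mu}$, $\mu\neq0$, the only equivalences being $(\sigma,\mu)\sim(\sigma^w,-\mu)$. Third, there are the summands of the $\pi^{\ts,0}$, each of which is irreducible or the sum of two inequivalent irreducibles. Finally, each non-tempered representation is a Langlands quotient $I^{\ts,s}:=\pi^{\ts,-s}/\ker\hat J_{-s}$ for a unique pair $(\sigma,s)$ with $\varepsilon_\sigma=1$ and $0<s\le\rho$. As its scalar product we use
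$$(v,v')_s:=(\dim\sigma)^{-1}(v,\hat J_{-s}v').$$
Here the sign of $\sigma(w)$ is chosen so that $(v_0,v_0)_s>0$ for all $s>0$, where $v_0\neq0$ is a fixed vector in a minimal $K$-type. For $0<s\le\rho$ we have
\begin{equation}\label{norms}
|(v,v)_s|\le Cs^{-1}\|v\|^2,\qquad (v_0,v_0)_s\ge C^{-1}.
\end{equation}
The first bound follows from $\int_Na(nw)^{-s-\rho}dn=O(s^{-1})$. The second holds since, by (\ref{fe}), the eigenvalue of $\hat J_{-s}$ on $v_0$ does not vanish at $s=0$.

Let $\cC(G)$ be the Harish-Chandra Schwartz space of $V_\vp$-valued functions. For $F\in\cC(G)$ and a matrix coefficient $c$ we put $(F,c):=\lim_{n\to\infty}\int_{|g|\le n}(F(g),c(g))\,dg$ if the limit exists. It does exist if $c$ is formed from a distribution vector and a $K$-finite vector of a tempered representation. Indeed, the integral converges absolutely after a power of $1+\Delta_K$, acting from the left, has been moved from $c$ to $F$. The same device extends the following part of the Plancherel theorem for $G$ from smooth vectors to distribution vectors.

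\begin{fact}[\cite{HC}, \cite{Ar}, {\cite[Chs.~12, 13]{Wa}}]\label{hc}
The continuous part of the Plancherel measure of $G$ is $q_\sigma(\mu)d\mu$ on $\hat M\times(0,\infty)$. The function $q_\sigma=q_{\sigma^w}$ is even, analytic on $\R$ and positive for $\mu\ne0$. It vanishes to order $0$ or $2$ at $0$, and all derivatives of $q_\sigma^{\pm1}$ grow at most polynomially at infinity. Suppose that $\mu\mapsto h(i\mu)/q_\sigma(\mu)$ is a Schwartz function, $\psi\in H^\sigma_\infty\otimes V_\vp$ and $v\in H^{\ts}_K$. Then
$$F=F[h,\psi,v]:=\int_\R h(i\mu)\,c^{i\mu}_{\psi,v}\,d\mu$$
belongs to $\cC(G)$. It is orthogonal to the matrix coefficients of the discrete series and of the $\pi^{\tilde\tau,-i\mu}$ with $\tau\neq\sigma,\sigma^w$. For $\mu\in\R$, $\phi\in H^\sigma_{-\infty}\otimes V_\vp$ and $v'\in H^{\ts}_K$ we have
\begin{equation}\label{temp}
(F,c^{i\mu}_{\phi,v'})=\frac{h(i\mu)}{q_\sigma(\mu)}(\psi,\phi)(v,v')+\varepsilon_\sigma\frac{h(-i\mu)}{q_\sigma(\mu)}(\psi,J\phi)(v,\tilde Jv').
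\end{equation}
In particular, $\|F\|^2_{L^2}\le2\|\psi\|^2\|v\|^2\int_\R|h(i\mu)|^2q_\sigma(\mu)^{-1}d\mu$.
\end{fact}

For a smooth function $\eta$ on $\R$ we put
\begin{equation}\label{packet}
F_\eta(g):=\int_Ke^{\rho b(g,k)}\eta(b(g,k))\langle\psi(k),v(\kappa(g^{-1}k))\rangle\,dk,\qquad h(\lambda):=\frac1{2\pi}\int_\R\eta(t)e^{-\lambda t}dt,
\end{equation}
where the second integral converges. If $\eta$ is a Schwartz function, then $F_\eta=F[h,\psi,v]$ by (\ref{mc}). If $\supp\eta\subset[t_0,\infty)$, then $F_\eta$ is supported in $(\supp\psi)[t_0]$. Let $\cP$ be the space of the functions $h$ obtained from $\eta\in C_c^\infty(\R)$, and let $\cP_0\subset\cP$ consist of those which are $O(\lambda^3)$ at $0$. Replacing $h$ by $e^{-t\lambda}h$ shifts $\eta$ to the right by $t$.

The next lemma is the counterpart of (\ref{temp}) for non-tempered representations.

\begin{lem}\label{radon}
Assume that $\supp\eta$ is bounded below, that $\eta$ grows at most exponentially, that $h$ extends meromorphically to $\C$, and that $F_\eta\in L^2(G)$. Let $\tau\in\hat M$ with $\varepsilon_\tau=1$, let $v'\in H^{\tilde\tau}_K$, and let $\phi\in H^\tau_{-\infty}\otimes V_\vp$ satisfy $\supp\phi\cap\supp\psi=\emptyset$. Then, as analytic functions of $s>0$,
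$$(F_\eta,c^s_{\phi,v'})=2\pi\,\delta_{\sigma\tau}\,h(s)\,(\psi,\hat J_s\phi)\,(v,v')_s .$$
\end{lem}
\begin{proof}
By Lemma \ref{horo} and (\ref{est}) the function $c^s_{\phi,v'}$ is square integrable on $\supp F_\eta$, and the left-hand side is analytic in $s$ and continuous in $\phi$. We may therefore assume that $\phi$ is smooth and $s$ is large. Then all integrals below converge absolutely. For $kM\in\supp\psi$ we have
\begin{align*}
\int_Nc^s_{\phi,v'}(kna_tk')\,dn&=\int_N\int_N\langle\phi(kn'w),v'(k'^{-1}a_{-t}n^{-1}n'w)\rangle\,dn'\,dn\\
&=e^{(\rho-s)t}\langle\hat J_s\phi(k),\hat J_{-s}v'(k'^{-1})\rangle .
\end{align*}
We insert (\ref{packet}) and substitute $g=kna_tk'$ for fixed $k$. This gives
$$(F_\eta,c^s_{\phi,v'})=\int_\R\eta(t)e^{-st}dt\int_K\int_K\big(\langle\psi(k),v(k')\rangle,\langle\hat J_s\phi(k),\hat J_{-s}v'(k')\rangle\big)\,dk\,dk'.$$
Now replace $k$ by $km$, integrate over $m\in M$, and use Schur's orthogonality relations.
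\end{proof}

\section{Abstract harmonic analysis on $\Gamma\backslash G$}\label{abs}

We start from an abstract decomposition
$$\LG\cong\int^\oplus_{\hat G}M_\pi\hat\otimes V_\pi\,d\nu(\pi),\qquad f\mapsto\hat f .$$
Apply the Gelfand--Kostyuchenko theorem to $C_c^\infty(\Gamma\backslash G,\vp)$. This is possible for every discrete $\Gamma$, see \cite{Be} and compare \cite[Sec.~8]{BO}. For almost all $\pi$ it identifies $M_\pi$ with a space of $\Gamma$-equivariant continuous linear maps $V_{\pi,\infty}\to V_\vp$, which we call invariant distribution vectors. For every compactly supported $f\in\LG$ and almost all $\pi$ we then have
\begin{equation}\label{gk}
(\hat f(\pi),m\otimes v)=\int_{\Gamma\backslash G}(f,c_{m,v})\,dg\qquad\mbox{for all }m\in M_\pi,\ v\in V_{\pi,\infty},
\end{equation}
where $c_{m,v}(g)=\langle m,\pi(g)v\rangle$. (One passes from smooth $f$ to general $f$ along a sequence whose transforms converge almost everywhere.) We may replace $\nu$ by any measure with respect to which it is absolutely continuous, if we rescale the scalar products and allow $M_\pi=0$. We give all atoms mass one. At an atom, $M_\pi$ is the space of all invariant distribution vectors with square integrable matrix coefficients.

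\begin{lem}\label{unfold}
Let $F\in\cC(G)$ have proper support, and put $u:=F^\Gamma$. Then for almost all $\pi$ we have $(\hat u(\pi),m\otimes v)=(F,c_{m,v})$ for all $m$ and $v$.
\end{lem}
\begin{proof}
Let $u_n$ be the push-down of the restriction of $F$ to $\{|g|\le n\}$. Then $\sum_n\|u-u_n\|^2<\infty$, so $\hat u_n\to\hat u$ almost everywhere. Apply (\ref{gk}) to $u_n$ and unfold.
\end{proof}

\begin{lem}\label{point}
There are finitely many $D_j\in\mathcal U(\mathfrak g)$ and a function $\theta\in L^2(\nu)$ such that for almost all $\pi$
$$|\langle m,v\rangle|\le\theta(\pi)\,\|m\|\sum_j\|\pi(D_j)v\| .$$
If $u\in\LG$ is a smooth $K$-finite vector, then $u(e)=\int\mathrm{ev}(\hat u(\pi))\,d\nu(\pi)$, where $\mathrm{ev}(m\otimes v):=\langle m,v\rangle$.
\end{lem}
\begin{proof}
A parametrix of a left invariant elliptic operator of high order provides $D_j$ and $f_j\in C_c(G)$ such that $c(e)=\sum_j\int_G\bar f_j\,D_jc\,dg$ for all smooth $c$. Apply this to $c_{m,v}$ and use (\ref{gk}) for $f=(f_j\otimes z)^\Gamma$, where $z$ runs through a basis of $V_\vp$. This proves the estimate. Applying it to $u$ and using Parseval's identity we obtain the second assertion.
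\end{proof}

For $\lambda=i\mu\neq0$ and for $\lambda=s>0$ let $M_{\sigma,\lambda}$ be the multiplicity space of $\pi^{\ts,-i\mu}$ and of $I^{\ts,s}$, respectively. We put $M_{\sigma,s}:=0$ if $(\sigma,s)$ is not the parameter of a unitary representation. The space $M_{\sigma,\lambda}$ consists of elements of $H^\sigma_{-\infty}\otimes V_\vp$ which are fixed by the action $\gamma\cdot_\lambda\phi:=(\pi^{\sigma,\lambda}(\gamma)\otimes\vp(\gamma))\phi$. The operator $J$ maps $M_{\sigma,i\mu}$ unitarily onto $M_{\sigma^w,-i\mu}$. Pulling $\nu$ back to each of the three half-lines of parameters we obtain a measure $\nu_\sigma$ on $(i\R\setminus0)\cup(0,\infty)$. By Lemma \ref{point} and (\ref{norms}) there is a Sobolev norm $\|\cdot\|_{-l}$ with
\begin{equation}\label{sob}
\|m\|_{-l}\le C\,\theta\,(|\lambda|^{-1}+|\lambda|^l)\,\|m\|,\qquad m\in M_{\sigma,\lambda}.
\end{equation}

\begin{lem}\label{supp}
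For $\nu_\sigma$-almost all $s>0$ the elements of $M_{\sigma,s}$ are supported on $\Lambda$.
\end{lem}
\begin{proof}
Let $f\in C^\infty(K)$ be supported over $\Omega$, and let $f'\in C_c^\infty(G)$ be left $K$-finite. The functions $F_n:=e^{\rho n}f*\delta_{a_n}*f'$, $n\ge1$, are supported in a fixed proper set. They are bounded in $L^2(G)$, since $F_n=O(e^{-\rho n})$ and $\vol(\supp F_n)=O(e^{2\rho n})$. Hence $\sum_nn^{-2}\|(\bar F_n\otimes z)^\Gamma\|^2<\infty$ for $z\in V_\vp$. By (\ref{gk}) we conclude that for almost all $s$, all $m\in M_{\sigma,s}$ and all $v\in H^{\ts}_K$
$$e^{\rho n}\int_Kf(k)\,c^s_{m,v'}(ka_n)\,dk=\int_GF_n\,c^s_{m,v}\,dg=O(n),\qquad v':=\pi^{\ts,-s}(f')v .$$
By Langlands' limit formula (see \cite[Cor.~6.3]{BO}), $e^{-sn}$ times the left-hand side tends to
$$\int_Kf(k)\Big\langle m(k),\int_{\bar N}v'(\bar n)\,d\bar n\Big\rangle\,dk ,$$
where $\bar N=wNw^{-1}$. This expression therefore vanishes. Let $f$ and $f'$ run through countable dense sets. The inner integrals span $V_{\ts}$, and so $m_{|\Omega}=0$.
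\end{proof}

\section{Wave packets and scalar products}\label{wave}

Let $\cT^\sigma\subset H^\sigma_\infty\otimes V_\vp$ be the space of sections with support in $\Omega$. Sections over $B$ are by definition $\cdot_\lambda$-invariant sections over $\Omega$, and $\res$ denotes the restriction of invariant distributions to $\Omega$. For $\psi\in\cT^\sigma$ we put
$$[\psi]_\lambda:=\sum_{\gamma\in\Gamma}(\gamma\cdot_\lambda\psi)_{|\Omega}\in C_c^\infty(B,\sigma_\lambda).$$
Choose $0\le\chi\in C^\infty(\Omega)$ with $\sum_\gamma\gamma^*\chi=1$ such that $\supp\chi\to B$ is proper. Using $\chi$ one sees that $\psi\mapsto[\psi]_\lambda$ is surjective, and that its kernel is spanned by the elements $\gamma\cdot_\lambda\psi-\psi$. For imaginary $\lambda$ the pointwise scalar product of two invariant sections is an invariant density. We obtain a Hilbert space $L^2(B,\sigma_{i\mu})$ with $(f,f'):=\int_\Omega\chi\,(f,f')$, and $([\psi]_{i\mu},f)=(\psi,f)$.

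By (\ref{sob}) and Lemma \ref{supp} we can define $r_\lambda\psi\in M_{\sigma,\lambda}$, for $\psi\in\cT^\sigma$ and almost all $\lambda$, by
$$(r_{i\mu}\psi,m)=(\psi,m),\qquad (r_s\psi,m)=(\psi,\hat J_sm)\qquad\mbox{for all }m\in M_{\sigma,\lambda}.$$
The brackets on the left are those of $M_{\sigma,\lambda}$. Those on the right are integrals over $K$.

\begin{lem}\label{ft}
Let $h\in\cP_0$, $\psi\in\cT^\sigma$, $v\in H^{\ts}_K$ and $u:=F[h,\psi,v]^\Gamma$. Put $z(\mu):=h(i\mu)q_\sigma(\mu)^{-1}\,r_{i\mu}\psi\otimes v$. Then almost everywhere
\begin{equation}\label{uhat}
\hat u(\pi^{\ts,-i\mu})=z(\mu)+\varepsilon_\sigma(J\otimes\tilde J)^{-1}z(-\mu)\quad(\mu\ne0),\qquad
\hat u(I^{\ts,s})=2\pi h(s)\,r_s\psi\otimes v,
\end{equation}
and $\hat u$ vanishes on the rest of $\hat G$.
\end{lem}
\begin{proof}
The packet has proper support by Lemma \ref{horo}. Combine Lemma \ref{unfold} with Fact \ref{hc} for tempered $\pi$, and with Lemmas \ref{supp} and \ref{radon} for the others. There is no contribution at $\mu=0$ since $h(i\mu)/q_\sigma(\mu)$ vanishes there.
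\end{proof}

Taking $v=v_0$ and using (\ref{norms}) we obtain, for $h\in\cP_0$ and $\psi$ supported in a fixed compact subset of $\Omega$,
\begin{equation}\label{rs}
\int_{(0,\infty)}|h(s)|^2\|r_s\psi\|^2\,d\nu_\sigma(s)\le C\|\psi\|^2 .
\end{equation}

\begin{prop}\label{scalar}
For $\psi\in\cT^\sigma$ we have the following equality of measures on $\R\setminus0$:
$$\|r_{i\mu}\psi\|^2\,d\nu_\sigma(i\mu)=\|[\psi]_{i\mu}\|^2_{L^2(B)}\;q_\sigma(\mu)\,d\mu .$$
\end{prop}
\begin{proof}
Let $h\in\cP_0$ and $\|v\|=1$. Put $F_t:=F[e^{-t\lambda}h,\psi,v]$ and $u_t:=F_t^\Gamma$. We compute the mean value of $\|u_t\|^2$ in two ways.

For $t\ge0$ the $F_t$ are supported in one proper set. Hence $\|u_t\|^2=\sum_{\gamma\in\Gamma'}(F_t,\gamma F_t)$ for every sufficiently large finite set $\Gamma'\subset\Gamma$, independently of $t$. By (\ref{temp}) and Parseval's identity on $G$,
$$(F_t,\gamma F_t)=\int_\R\frac{|h(i\mu)|^2}{q_\sigma(\mu)}(\psi,\gamma\cdot_{i\mu}\psi)\,d\mu+\varepsilon_\sigma\int_\R e^{2it\mu}f_\gamma(\mu)\,d\mu$$
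with an integrable function $f_\gamma$. The Riemann--Lebesgue lemma gives
\begin{equation}\label{geo}
\lim_{t\to\infty}\|u_t\|^2=\int_\R\frac{|h(i\mu)|^2}{q_\sigma(\mu)}\|[\psi]_{i\mu}\|^2\,d\mu .
\end{equation}

On the other hand we have (\ref{uhat}). The non-tempered part of $\hat u_t$ is $e^{-ts}$ times that of $\hat u_0$, so it tends to zero in norm. If $\varepsilon_\sigma=0$, the remaining part has squared norm $\int_{\R\setminus0}\|z(\mu)\|^2d\nu_\sigma$. If $\varepsilon_\sigma=1$, its squared norm is
$$\int_{\mu>0}\|e^{-it\mu}z(\mu)+e^{it\mu}(J\otimes\tilde J)^{-1}z(-\mu)\|^2\,d\nu_\sigma .$$
The mean of the integrand over $t\in[0,T]$ tends to $\|z(\mu)\|^2+\|z(-\mu)\|^2$ and is at most twice this limit. The limit is integrable by Fatou's lemma and (\ref{geo}). By dominated convergence we obtain in both cases
$$\int_{\R\setminus0}\frac{|h(i\mu)|^2}{q_\sigma(\mu)^2}\|r_{i\mu}\psi\|^2\,d\nu_\sigma=\int_\R\frac{|h(i\mu)|^2}{q_\sigma(\mu)}\|[\psi]_{i\mu}\|^2\,d\mu .$$
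Polarize this identity in $h$ and apply it to the pairs $(h,e^{-t\lambda}h)$, $t\in\R$. The two finite measures under the integrals then have the same Fourier transform, so they coincide. Finally, $h$ can be chosen non-zero at any given $i\mu\ne0$.
\end{proof}

\begin{kor}\label{mult}
We can choose $\nu$ such that $d\nu_\sigma(i\mu)=q_\sigma(\mu)d\mu$ for all $\sigma$. With this choice the following holds for almost all $\mu$.
\begin{enumerate}
\item The map $[\psi]_{i\mu}\mapsto r_{i\mu}\psi$ extends to an isometry $\iota_{\sigma,\mu}:L^2(B,\sigma_{i\mu})\to M_{\sigma,i\mu}$.
\item For $m\in M_{\sigma,i\mu}$ the distribution $\res(m)$ is square integrable and equals $\iota_{\sigma,\mu}^*m$.
\item The ranges of $\iota_{\sigma,\mu}$ and $J^{-1}\iota_{\sigma^w,-\mu}$ span a dense subspace of $M_{\sigma,i\mu}$.
\end{enumerate}
\end{kor}
\begin{proof}
Let $E\subset\R\setminus0$ be a Lebesgue null set. We apply Proposition \ref{scalar} to countable dense subsets of $\cT^\sigma$ and $\cT^{\sigma^w}$. For $\nu_\sigma$-almost all $\mu\in E$ it follows that $m$ and $Jm$ vanish on $\Omega$ for every $m\in M_{\sigma,i\mu}$. Then $M_{\sigma,i\mu}=0$ by Fact \ref{uc}. Thus the singular part of the measure can be discarded, which proves the first claim.

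Assertion 1 now follows from the proposition by continuity in $\psi$. Assertion 2 follows from $(\iota_{\sigma,\mu}[\psi]_{i\mu},m)=(\psi,m)$. If $m$ is orthogonal to both ranges, then $\res(m)=0$ and $\res(Jm)=0$, and Fact \ref{uc} gives $m=0$.
\end{proof}

From now on $\nu$ is chosen in this way.

\section{Holomorphic continuation of $\ext$}\label{contsec}

For $\Ree\lambda>\delta_\Gamma$ and $\psi\in\cT^\sigma$ the series
$$e_\lambda\psi:=\sum_{\gamma\in\Gamma}\gamma\cdot_\lambda\psi$$
converges in $H^\sigma_{-\infty}\otimes V_\vp$ and is holomorphic in $\lambda$. This follows from $\langle\gamma\cdot_\lambda\psi,v\rangle=\vp(\gamma)c^\lambda_{\psi,v}(\gamma^{-1})$, (\ref{mc}) and Lemma \ref{horo}. The extension map of \cite{BO} is given by $\ext_\lambda[\psi]_\lambda=e_\lambda\psi$, and the matrix coefficients of $e_\lambda\psi$ are the Eisenstein series. Let $\Sigma_\sigma$ be the smallest closed subset of $(0,\infty)$ which carries all the measures $\|r_s\psi\|^2d\nu_\sigma(s)$, $\psi\in\cT^\sigma$.

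\begin{theorem}\label{cont}
\mbox{}
\begin{enumerate}
\item We have $\Sigma_\sigma\subset(0,\delta_\Gamma]$, and $e_\lambda$ extends holomorphically to $\{\Ree\lambda>0\}\setminus\Sigma_\sigma$. There it induces a map $\ext_\lambda$ from $C_c^\infty(B,\sigma_\lambda)$ to invariant distributions such that $\res\circ\ext_\lambda=\mathrm{id}$.
\item For every $\psi\in\cT^\sigma$ and almost all $\mu$ we have $\lim_{\epsilon\downarrow0}e_{\epsilon+i\mu}\psi=\iota_{\sigma,\mu}[\psi]_{i\mu}$.
\item In the sense of vague convergence of distribution-valued measures on $(0,\infty)$,
$$dE_\psi(s):=\lim_{\epsilon\downarrow0}\frac1{2\pi i}(e_{s-i\epsilon}\psi-e_{s+i\epsilon}\psi)\,ds=r_s\psi\,d\nu_\sigma(s).$$
\end{enumerate}
\end{theorem}
\begin{proof}
Fix a compact set $Q\subset\Omega$ and let $\supp\psi\subset Q$. Let $h\in\lambda\cP_0$. After shifting $\eta$ to the right we can assume, by Lemma \ref{horo}, that $u_t:=F[e^{-t\lambda}h,\psi,v]^\Gamma$ vanishes at the identity for all $t\ge0$ and all $v$. Such an $h$ can be chosen non-zero at any given $\lambda\ne0$.

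We combine (\ref{sob}), Corollary \ref{mult}, and (\ref{rs}) for $h/\lambda$ with the Cauchy--Schwarz inequality. Since $\theta\in L^2(\nu)$, this gives
\begin{equation}\label{boch}
\int_\R|h(i\mu)|\,\|r_{i\mu}\psi\|_{-l}\,d\mu+\int_{(0,\rho]}|h(s)|\,\|r_s\psi\|_{-l}\,d\nu_\sigma(s)\le C\|\psi\| .
\end{equation}
By Lemmas \ref{point} and \ref{ft} we have $u_t(e)=2\pi\langle y(t),v\rangle$ for all $t\in\R$, where
$$y(t):=\frac1{2\pi}\int_\R e^{-it\mu}h(i\mu)\,r_{i\mu}\psi\,d\mu+\int_{\Sigma_\sigma}e^{-ts}h(s)\,r_s\psi\,d\nu_\sigma(s).$$
Hence $y(t)=0$ for $t\ge0$. Consider the Cauchy integral
$$\mathcal K(\lambda):=\frac1{2\pi}\int_\R\frac{h(i\mu)\,r_{i\mu}\psi}{\lambda-i\mu}\,d\mu+\int_{\Sigma_\sigma}\frac{h(s)\,r_s\psi}{\lambda-s}\,d\nu_\sigma(s).$$
For $\Ree\lambda<0$ it equals $-\int_0^\infty e^{\lambda t}y(t)\,dt=0$. For $\Ree\lambda>\rho$ it equals $\int_{-\infty}^0e^{\lambda t}y(t)\,dt=\int_\R e^{\lambda t}y(t)\,dt$. From (\ref{packet}) and (\ref{mc}) we get
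$$\int_\R e^{\lambda t}F_{\eta(\cdot-t)}\,dt=2\pi h(\lambda)\,c^\lambda_{\psi,v}.$$
For $\Ree\lambda>\rho$ we can sum this over $\Gamma$, the convergence being absolute by Lemma \ref{horo}. Evaluation at the identity yields
\begin{equation}\label{cauchy}
h(\lambda)\,e_\lambda\psi=\mathcal K(\lambda).
\end{equation}

As $h$ varies, (\ref{cauchy}) continues $e_\lambda$ to the connected set $\{\Ree\lambda>0\}\setminus\Sigma_\sigma$. By (\ref{boch}) the result is a holomorphic family of bounded operators from sections supported in $Q$, with the $L^2$-norm, to a Sobolev space. The identities $e_\lambda(\gamma\cdot_\lambda\psi)=e_\lambda\psi=\gamma\cdot_\lambda e_\lambda\psi$ and $\res(e_\lambda\psi)=[\psi]_\lambda$ therefore persist, and $\ext_\lambda$ is well defined.

For $\mu\ne0$ and $\epsilon\downarrow0$ we have
$$\mathcal K(\epsilon+i\mu)=\mathcal K(\epsilon+i\mu)-\mathcal K(-\epsilon+i\mu)=\frac1\pi\int_\R\frac{\epsilon\,h(i\mu')\,r_{i\mu'}\psi}{\epsilon^2+(\mu-\mu')^2}\,d\mu'+O(\epsilon).$$
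This Poisson integral tends to $h(i\mu)r_{i\mu}\psi$ at every Lebesgue point, which proves 2.

Near a point of $(0,\infty)$ with $h\neq0$, the function $e_\lambda\psi$ differs by a holomorphic function from the Cauchy transform of the restriction of $r_s\psi\,d\nu_\sigma$ to a neighbourhood of that point. So 3 is the Stieltjes inversion formula. Since $e_\lambda\psi$ is holomorphic for $\Ree\lambda>\delta_\Gamma$, it follows that $\Sigma_\sigma\subset(0,\delta_\Gamma]$.
\end{proof}

By the theorem, the following objects are determined by the series $e_\lambda$ alone.

\begin{ddd}\label{scat}
For almost all $\mu$ we write $\ext_{i\mu}$ for the boundary value $\iota_{\sigma,\mu}$, and we define the scattering matrix by
$$S_{\sigma,i\mu}:=\res\circ J\circ\ext_{i\mu}:\ L^2(B,\sigma_{i\mu})\to L^2(B,\sigma^w_{-i\mu}).$$
For $\psi,\psi'\in\cT^\sigma$ we define a measure on $(0,\infty)$ by $d\nu_{\psi,\psi'}(s):=(\hat J_s\,dE_\psi(s),\psi')$.
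\end{ddd}

By Corollary \ref{mult} and the definition of $r_s$,
\begin{equation}\label{SS}
S_{\sigma,i\mu}=(J^{-1}\iota_{\sigma^w,-\mu})^*\,\iota_{\sigma,\mu},\qquad d\nu_{\psi,\psi'}(s)=(r_s\psi,r_s\psi')\,d\nu_\sigma(s).
\end{equation}
In particular, $\|S_{\sigma,i\mu}\|\le1$.

\section{Invariant distributions on porous limit sets}\label{limit}

\begin{theorem}\label{por}
Assume that $\Lambda$ is porous and not a single point. Let $\mu\ne0$, and let $\phi\in H^\sigma_{-\infty}\otimes V_\vp$ be $\cdot_{i\mu}$-invariant and supported on $\Lambda$. If $\res(J\phi)$ is square integrable over $B$, then $\phi=0$. Consequently, $\ext_{i\mu}:L^2(B,\sigma_{i\mu})\to M_{\sigma,i\mu}$ and $S_{\sigma,i\mu}$ are unitary for almost all $\mu$.
\end{theorem}

We may assume that $\Lambda$ has at least two points. Let $|f|_l:=\sum_{j\le l}\sup|\nabla^jf|$ be the $K$-invariant $C^l$-norm on $H^{\ts}_\infty$, where $\nabla^jf$ carries the operator norm of a multilinear map, and let $|\cdot|_{-l}$ be the dual norm. Put
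$$Z:=\{g\in G\mid d(go,X_\Lambda)\le1\},\qquad\phi_g:=\pi^{\sigma,i\mu}(g^{-1})\phi,\qquad\cN(g):=|\phi_g|_{-l}.$$
The function $\cN$ is left $\Gamma$-invariant.

\begin{lem}\label{core}
Under the assumptions of Theorem \ref{por} we have $\cN\in L^2(\Gamma\backslash Z)$ for large $l$.
\end{lem}
\begin{proof}
We first compare $\cN$ at different points of $Z$. Choose $T\ge1$ so large that every ray from a point of $Zo$ to a point of $\Lambda$ is within $1/2$ of $X_\Lambda$ at time $T$. Choose an open neighbourhood $O$ of $eP$ such that $d(ka_To,a_To)\le1/2$ for $kM\in O$, and such that the derivative of $a_T$ has norm at most $1/2$ on $a_T^{-1}O$. Cover $\partial X$ by sets $k_1O,\dots,k_nO$, take a subordinate partition of unity $\{\chi_j\}$, and put $g_j:=k_ja_T$. If $g\in Z$ and $\supp\phi_g\subset g^{-1}\Lambda$ meets $k_jO$, then $gg_j\in Z$. By the chain rule,
$$|\pi^{\ts,-i\mu}(g_j^{-1})(\chi_jf)|_l\le C_02^{-l}|f|_l+C_l|f|_{l-1},$$
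where $C_0$ is independent of $l$. Let $\Theta$ be convolution with a smooth probability density on $K$ concentrated near the identity. It maps $C^l$ to $C^{l+1}$, we have $|f-\Theta f|_l\le2|f|_l$, and we can arrange that $C_l|f-\Theta f|_{l-1}\le C_02^{-l}|f|_l$. Pairing $\phi_g$ with $f=\Theta f+\sum_j\chi_j(f-\Theta f)$ we find
\begin{equation}\label{ly}
\cN(g)\le3C_02^{-l}\sum_{j:\,gg_j\in Z}\cN(gg_j)+C_l'\,|\phi_g|_{-l-1},\qquad g\in Z.
\end{equation}

Next we estimate the last term. Let $r$ be the porosity constant, let $O_1\subset\partial X$ be a ball of radius $4r$, and let $O_2$ be the concentric ball of radius $r$. For every $\epsilon>0$ there is $C_\epsilon$ such that all distributions $\phi'$ vanishing on $O_1$ satisfy
$$|\phi'|_{-l-1}\le\epsilon|\phi'|_{-l}+C_\epsilon\|J\phi'\|_{L^2(O_2)}.$$
Otherwise the compactness of $(C^l)'\to(C^{l+1})'$ would produce $\phi'\ne0$ vanishing on $O_1$ such that $J\phi'$ vanishes on $O_2$, contrary to Fact \ref{uc}. By $K$-invariance $C_\epsilon$ does not depend on the centre of the balls. Put
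$$\Omega(g):=\{\xi\in\Omega\mid\mathrm{dist}(g^{-1}\xi,g^{-1}\Lambda)\ge3r\},\qquad D(g)^2:=\int_{\Omega(g)}|J\phi|^2 .$$
By porosity we can take $O_1\subset g^{-1}\Omega$, and then $gO_2\subset\Omega(g)$. Since $|J\phi|^2$ transforms as a density, (\ref{ly}) becomes
\begin{equation}\label{ly2}
\cN(g)\le6C_02^{-l}\sum_{j:\,gg_j\in Z}\cN(gg_j)+C_l''D(g),\qquad g\in Z.
\end{equation}

We claim that $D\in L^2(\Gamma\backslash Z)$. Let $g\in Z$ and $\xi=kM\in\Omega(g)$. Every $x\in X_\Lambda$ lies within a bounded distance of a ray from $go$ to $\Lambda$, and this ray makes an angle at least $3r$ with the ray to $\xi$. Hence $b(x,k)\le b(g,k)-d(x,go)+C$. Since $b(\Pi(\xi),k)\ge b(g,k)-1$, it follows that $d(go,\Pi(\xi))\le C+1$. Therefore
$$\int_{\Gamma\backslash Z}D^2\,dg=\int_B\vol\{g\in Z\mid\xi\in\Omega(g)\}\,|J\phi(\xi)|^2\le C\|\res(J\phi)\|^2<\infty .$$

Finally, $\phi$ has finite order $l_0$. Thus $\cN(g)\le Ce^{L\,d(go,\Gamma o)}$, with $L\ge0$ independent of $l\ge l_0$. Put $L':=L+\rho+1$ and $\omega_R(g):=\exp(-L'\max\{0,d(go,\Gamma o)-R\})$. Then $\omega_R\cN\in L^2(\Gamma\backslash Z)$ and $\omega_R(g)\le e^{L'T}\omega_R(gg_j)$. Choose $l$ with $6C_02^{-l}ne^{L'T}\le1/2$. By (\ref{ly2}) and the right invariance of the measure,
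$$\|\omega_R\cN\|_{L^2(\Gamma\backslash Z)}\le2C_l''\|D\|_{L^2(\Gamma\backslash Z)}.$$
Now let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{por}]
Let $\{v_j\}$ be an orthonormal basis of an irreducible $K$-submodule of $H^{\ts}_K$. The functions $c^{i\mu}_{\phi,v_j}$ are the components of a $\Gamma$-invariant section $u$ of a Hermitian bundle over $X$, a Poisson transform of $\phi$. It is an eigensection of the Casimir operator, hence of $\nabla^*\nabla$, with real eigenvalue. Thus $\Psi:=\Imm(\nabla u,u)$ is a coclosed $\Gamma$-invariant one-form. By (\ref{asy}) and Schur's lemma there is $c_1>0$ such that, locally uniformly for $kM\in\Omega$,
\begin{equation}\label{flux}
\Psi(\partial_t)(ka_to)=-c_1\mu\,e^{-2\rho t}\big(|J\phi(k)|^2+o(1)\big).
\end{equation}

The components of $\nabla u$ are again matrix coefficients of $\phi$. We apply (\ref{est}) to $\phi_g$ with $go=\Pi(x)$. Its constant is uniform because of the angle condition at $\Pi(x)$. Since $\cN$ changes by a bounded factor under bounded right translations, we obtain
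$$|\Psi(x)|\le Ce^{-2\rho d(x,go)}\cN(g)^2\qquad\mbox{whenever }d(go,\Pi(x))\le1 .$$
Averaging over these $g$, which lie in $Z$, and using Lemma \ref{core} we get
\begin{equation}\label{int}
\int_{\Gamma\backslash G}e^{-d(yo,X_\Lambda)}|\Psi(yo)|\,dy\le C\int_Ge^{-(2\rho+1)|y|}dy\int_{\Gamma\backslash Z}\cN^2\,dg<\infty .
\end{equation}

Let $\zeta$ be a compactly supported Lipschitz function on $X_\Lambda$. Then $\zeta\circ\Pi$ has compact support in $X\cup\Omega$. Stokes' formula on large balls and (\ref{flux}) give
$$\int_X(d(\zeta\circ\Pi),\Psi)=-c_2\mu\int_\Omega(\zeta\circ\Pi)\,|J\phi|^2,\qquad c_2>0,$$
with an absolutely convergent left-hand side. The function $\zeta_R:=\max\{0,1-d(\cdot,\Gamma o)/R\}$ on $X_\Lambda$ is the sum of the $\Gamma$-translates of such a $\zeta$. Hence
$$\int_{\Gamma\backslash G}(d(\zeta_R\circ\Pi),\Psi)=-c_2\mu\int_B(\zeta_R\circ\Pi)\,|J\phi|^2 .$$
Since $|d(\zeta_R\circ\Pi)(x)|\le2R^{-1}e^{-d(x,X_\Lambda)}$, the left-hand side is $O(R^{-1})$ by (\ref{int}). Letting $R\to\infty$ we find $\res(J\phi)=0$, and so $\phi=0$ by Fact \ref{uc}.

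If $m\in M_{\sigma,i\mu}$ is orthogonal to the range of $\ext_{i\mu}$, then $\res(m)=0$ and $\res(Jm)$ is square integrable by Corollary \ref{mult}. Thus $m=0$. The same applies to $(\sigma^w,-\mu)$, and $S_{\sigma,i\mu}$ is unitary by (\ref{SS}).
\end{proof}

\section{Square integrable invariant distribution vectors}\label{disc}

Following \cite{BO}, we call a $\cdot_\lambda$-invariant distribution $\phi$ \emph{stable} if both $\phi$ and $\hat J_\lambda\phi$ vanish on $\Omega$. By Fact \ref{uc}, non-zero stable distributions with $\Ree\lambda\ge0$ can exist only for $\lambda\in I_\sigma$ and $\sigma\ne1$.

\begin{lem}\label{zero}
Let $\pi$ be an irreducible summand of $\pi^{\ts,0}$ which is an atom of $\nu$. Then every $m\in M_\pi$, extended by zero to the complementary summand, is stable.
\end{lem}
\begin{proof}
Choose $h\in\cP$ such that $h(i\mu)/q_\sigma(\mu)$ is smooth and equals $1$ at $0$. Let $\psi\in\cT^\sigma$, let $0\ne v\in V_\pi$ be $K$-finite, and put $F_t:=F[e^{-t\lambda}h,\psi,v]$. At $\mu=0$ the operators $\tilde J$ and $J$ multiply $v$ and $m$ by mutually inverse scalars. Hence (\ref{temp}) gives
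$$(F_t,c^0_{m,v})=(1+\varepsilon_\sigma)(\psi,m)\|v\|^2\qquad\mbox{for all }t .$$
For $t\to\infty$ the $F_t$ are bounded in $L^2(G)$, and their supports go to infinity inside a fixed proper set. On this set $c^0_{m,v}$ is square integrable. So the left-hand side tends to zero, and $m_{|\Omega}=0$. Now (\ref{asy}) applies, and square integrability forces its leading coefficient to vanish for all $K$-finite $v\in V_\pi$. Since the vectors $v^w$ exhaust $V_{\ts}$, we obtain $(\hat J_0m)_{|\Omega}=0$.
\end{proof}

We turn to the discrete series. The difficulty is that such a representation can be a limit of non-tempered representations in the support of $\nu$. Approximate eigenfunctions alone therefore do not show that it occurs discretely. We compare two discrete series representations which have the same non-tempered neighbours. The following fact is a consequence of Schmid's character identity \cite{Sch} for a non-compact simple root. It can also be read off from the composition series in \cite[Ch.~5]{Co}.

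\begin{fact}\label{schmid}
For every discrete series representation $\pi_+$ there are a discrete series representation $\pi_-\not\cong\pi_+$, a representation $\sigma\in\hat M$ with $\varepsilon_\sigma=1$, and $s_0>0$ such that the submodule $W:=\ker\hat J_{-s_0}$ of $(\pi^{\ts,-s_0},H^{\ts}_K)$ is infinitesimally equivalent to $\pi_+\oplus\pi_-$.
\end{fact}

Fix $K$-finite vectors $0\ne v_\pm\in\pi_\pm$, viewed as elements of $W$. For smooth $\psi$ the function $c^{s_0}_{\psi,v_\pm}$ is a smooth matrix coefficient of $\pi_\pm$, so it lies in $\cC(G)$. We obtain continuous $\pi^{\sigma,s_0}$-invariant seminorms $\|\psi\|_\pm:=\|c^{s_0}_{\psi,v_\pm}\|_{L^2(G)}$.

Let $h_0\in\cP_0$ correspond to $\eta_0$ and satisfy $2\pi h_0(s_0)=1$. Put $\eta(t):=\int_{-\infty}^te^{s_0(t-t')}\eta_0(t')\,dt'$. Its transform is $h(\lambda)=h_0(\lambda)/(\lambda-s_0)$. Moreover, $\eta(t)-e^{s_0t}$ is a Schwartz function whose transform is the restriction of $h$ to $i\R$. Hence the functions (\ref{packet}) formed with $\eta$ and $v_\pm$ are
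\begin{equation}\label{Fpm}
F_\pm[\psi]=F[h,\psi,v_\pm]+c^{s_0}_{\psi,v_\pm}\in\cC(G).
\end{equation}
They are supported in a union of horoballs, and Lemma \ref{radon} applies to them.

\begin{lem}\label{jantzen}
For $s$ near $s_0$ we have $|(v_+,v_+)_s|\le C\big(|(v_-,v_-)_s|+(s-s_0)^2\big)$.
\end{lem}
\begin{proof}
The form $(\cdot,\cdot)_{s_0}$ has radical $W$. Therefore $\beta:=\frac d{ds}\big|_{s_0}(\cdot,\cdot)_s$ is an invariant Hermitian form on $W$. It is the orthogonal sum of multiples of the scalar products of $\pi_\pm$. There is nothing to prove if $\beta(v_+,v_+)=0$. Assuming $\beta(v_+,v_+)\ne0$, we show that $\beta$ is non-degenerate. Then $(v_-,v_-)_s$ has a simple zero at $s_0$, and the lemma follows.

For $\psi,\phi\in H^\sigma_\infty$ with disjoint supports, Lemma \ref{radon} at $s=s_0$ and (\ref{Fpm}) give
$$(c^{s_0}_{\psi,v_+},c^{s_0}_{\phi,v_+})_{L^2(G)}=\beta(v_+,v_+)\,(\psi,\hat J_{s_0}\phi).$$
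The left-hand side is a continuous invariant form on all of $H^\sigma_\infty$. Hence there is an intertwining operator $L$ from $\pi^{\sigma,s_0}$ to $\pi^{\sigma,-s_0}$ whose kernel agrees with that of $\hat J_{s_0}$ off the diagonal.

We deduce that $\hat J_\lambda$ is regular at $s_0$. Consider $\ell_\lambda(f):=(\hat J_\lambda f)(e)$ and $\ell(f):=(Lf)(e)$ as distributions on $\bar N\subset\partial X$. With a suitable sign of the generator $\mathcal E$ of conjugation by $A$, equivariance means that $\mathcal E\ell_\lambda=2\lambda\ell_\lambda$ and $\mathcal E\ell=2s_0\ell$. Write $\ell_\lambda=(\lambda-s_0)^{-1}\ell'+\ell''+O(\lambda-s_0)$. Then
$$(\mathcal E-2s_0)\ell'=0,\qquad(\mathcal E-2s_0)(\ell''-\ell)=2\ell'.$$
Both $\ell'$ and $\ell''-\ell$ are supported at the identity, and $\mathcal E$ is diagonalizable on such distributions. Thus $\ell'=0$, and the residue of $\hat J_\lambda$ vanishes by $K$-equivariance. By complex conjugation the same holds for $\ts$.

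Since $W\ne0$, equation (\ref{fe}) for $\ts$ shows that $p_{\ts}^{-1}$ has a zero at $s_0$, necessarily a simple one, and that $\hat J_{s_0}$ maps $H^{\ts}_K$ into $W$. We differentiate (\ref{fe}) at $s_0$ and pair with $0\ne v\in W$. Since $v$ is orthogonal to the range of $\hat J_{-s_0}$, we get
$$\dim\sigma\cdot\beta(v,\hat J_{s_0}v)=(p_{\ts}^{-1})'(s_0)\,\|v\|^2\ne0 .\qedhere$$
\end{proof}

\begin{prop}\label{ds}
If $\Gamma$ meets the centre of $G$ trivially, then every discrete series representation $\pi_+$ has infinite multiplicity in $\LG$.
\end{prop}
\begin{proof}
Some point of $\Omega$ has trivial stabilizer, and after a conjugation we can assume that it is $eP$. By Lemma \ref{horo} there are a compact neighbourhood $Q\subset\Omega$ of $eP$ and a number $t_0$ such that the $\Gamma$-translates of $Q[t_0]$ are disjoint. We take $\supp\eta_0\subset[t_0,\infty)$. We regard $H^\sigma_\infty$ as a subspace of $H^\sigma_\infty\otimes V_\vp$ by means of a unit vector in $V_\vp$. For $\supp\psi\subset Q$ put $u_\pm:=F_\pm[\psi]^\Gamma$. Then $\|u_\pm\|=\|F_\pm[\psi]\|$. By (\ref{Fpm}) and Fact \ref{hc},
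$$\|u_+\|\ge\|\psi\|_+,\qquad\|u_-\|\le\|\psi\|_-+C\|\psi\|.$$
Here and below the constants are independent of $\psi$.

Let $P_+$ be the projection onto the $\pi_+$-isotypic subspace. We estimate $u_+-P_+u_+$ by means of Lemma \ref{unfold}. On the tempered representations other than $\pi_+$ only the first term of (\ref{Fpm}) contributes. Its contribution is given by the first formula in (\ref{uhat}), and has norm at most $C\|\psi\|$ by Corollary \ref{mult}. By Lemma \ref{radon} the only non-tempered representations which contribute are the $I^{\ts,s}$, and
$$\|\hat u_\pm(I^{\ts,s})\|^2=4\pi^2\frac{|h_0(s)|^2}{(s-s_0)^2}\,(v_\pm,v_\pm)_s\,\|r_s\psi\|^2\qquad(s\ne s_0).$$
The same lemma shows that $\hat u_+(I^{\ts,s_0})=r_{s_0}\psi\otimes v_1$ with a vector $v_1$ independent of $\psi$. By Lemma \ref{jantzen}, on a neighbourhood of $s_0$ we therefore have
$$\|\hat u_+(I^{\ts,s})\|^2\le C\big(\|\hat u_-(I^{\ts,s})\|^2+|h_0(s)|^2\|r_s\psi\|^2\big).$$
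Outside this neighbourhood $\hat u_+(I^{\ts,s})$ is a bounded multiple of the transform of $F[h_0,\psi,v_+]^\Gamma$. Using (\ref{rs}) we arrive at
\begin{equation}\label{key}
\|\psi\|_+\le\|P_+u_+\|+C(\|\psi\|_-+\|\psi\|).
\end{equation}

Let $\psi_0\in H^\sigma_\infty$ vanish near $wP$, and put $\psi_n:=\pi^{\sigma,s_0}(a_n)\psi_0$. For large $n$ we have $\supp\psi_n\subset Q$. Moreover $\|\psi_n\|=O(e^{-s_0n})$ and $\|\psi_n\|_\pm=\|\psi_0\|_\pm$. The first term of $F_+[\psi_n]$ in (\ref{Fpm}) tends to zero in norm, and the second is the left translate by $a_n$ of a fixed function. So the corresponding $u_+$ tend to zero weakly. Suppose that $\pi_+$ has finite multiplicity. Since the $u_+$ involve only a fixed finite set of $K$-types, it follows that $\|P_+u_+\|\to0$. Then (\ref{key}) gives
\begin{equation}\label{false}
\|\psi_0\|_+\le C\|\psi_0\|_-\qquad\mbox{for all $\psi_0$ vanishing near }wP.
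\end{equation}

Restriction to $W$ defines a continuous equivariant map $\mathrm{pr}$, with dense range, from $H^\sigma_\infty$ to the dual of the Hilbert space $V_{\pi_+}\oplus V_{\pi_-}$. Up to constant factors, $\|\psi\|_\pm$ are the norms of the two components of $\mathrm{pr}(\psi)$. By (\ref{false}) the vectors $\mathrm{pr}(\psi_0)$ are not dense, so they annihilate some $0\ne z\in V_{\pi_+}\oplus V_{\pi_-}$. Then ${}^t\mathrm{pr}(z)$ is a distribution supported at $wP$, and it generates a finite-dimensional $A$-module. Since ${}^t\mathrm{pr}$ is injective, so does $z$. This is impossible, because matrix coefficients of the discrete series vanish at infinity.
\end{proof}

\section{The Plancherel theorem and spectral decompositions}\label{final}

We now define the four model spaces. For $\sigma\in\hat M$ and almost all $\mu>0$ let $N_{\sigma,\mu}$ be the Hausdorff completion of $L^2(B,\sigma_{i\mu})\oplus L^2(B,\sigma^w_{-i\mu})$ with respect to
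\begin{equation}\label{N}
\|f\oplus f'\|^2:=\|f\|^2+2\Ree(S_{\sigma,i\mu}f,f')+\|f'\|^2 .
\end{equation}
If $S_{\sigma,i\mu}$ is unitary, then $N_{\sigma,\mu}=L^2(B,\sigma_{i\mu})$. We put
$$\cH_{ac}:=\bigoplus_{\sigma\in\hat M}\int^\oplus_{(0,\infty)}N_{\sigma,\mu}\hat\otimes\pi^{\ts,-i\mu}\;q_\sigma(\mu)\,d\mu .$$
For square integrable families with compact support in $(0,\infty)$ and for $v\in H^{\ts}_K$, the wave packet of Eisenstein series is defined by
\begin{equation}\label{wp1}
(f_\mu\oplus f'_\mu)\otimes v\ \longmapsto\ \int_0^\infty c^{i\mu}_{\phi_\mu,v}\;q_\sigma(\mu)\,d\mu,\qquad\phi_\mu:=\ext_{i\mu}f_\mu+J^{-1}\ext_{-i\mu}f'_\mu .
\end{equation}

Let $\cH_{\mathrm{res}}$ be the Hilbert sum, over all $\sigma$ with $\varepsilon_\sigma=1$, of the Hausdorff completions of $C_c(0,\infty)\otimes\cT^\sigma\otimes H^{\ts}_K$ with respect to
$$(\alpha\otimes\psi\otimes v,\ \alpha'\otimes\psi'\otimes v'):=\int_{\Sigma_\sigma}\alpha(s)\overline{\alpha'(s)}\,(v,v')_s\,d\nu_{\psi,\psi'}(s).$$
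By (\ref{SS}) each summand is a direct integral over $\Sigma_\sigma$ of multiples of $I^{\ts,s}$. The corresponding wave packets are
\begin{equation}\label{wp2}
\alpha\otimes\psi\otimes v\ \longmapsto\ \Big(g\mapsto\int_{\Sigma_\sigma}\alpha(s)\,\langle dE_\psi(s),\pi^{\ts,-s}(g)v\rangle\Big).
\end{equation}

Finally, let $M^d_\pi$ be the space of invariant distribution vectors of $\pi$ with square integrable matrix coefficients, normed by $\|m\|\,\|v\|=\|c_{m,v}\|$. If $\pi=I^{\ts,s}$, or if $\pi$ is a summand of $\pi^{\ts,0}$, let $U_\pi\subset M^d_\pi$ be the subspace of stable elements. In the second case we put $s:=0$. We define the Hilbert sums
$$\cH_{cusp}:=\bigoplus_{\pi\ \mathrm{discrete\ series}}M^d_\pi\hat\otimes V_\pi,\qquad\cH_U:=\bigoplus_\pi U_\pi\hat\otimes V_\pi .$$

\begin{theorem}\label{main}
Let $\Gamma\subset G$ be any discrete subgroup with $\Omega\ne\emptyset$, and let $\vp$ be a finite-dimensional unitary representation of $\Gamma$. The wave packets (\ref{wp1}), (\ref{wp2}) and the matrix coefficient maps extend to a unitary equivalence of $G$-representations
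$$\cH_{ac}\oplus\cH_{cusp}\oplus\cH_{\mathrm{res}}\oplus\cH_U\ \cong\ \LG .$$
Moreover, the following holds.
\begin{enumerate}
\item If $\Gamma$ meets the centre of $G$ trivially, then almost all unitary principal series representations and all discrete series representations have infinite multiplicity. Hence $\cH_{ac}\oplus\cH_{cusp}\cong L^2(G)$.
\item We have $\Sigma_\sigma\subset(0,\delta_\Gamma]$. If $U_\pi\ne0$, then $\sigma\ne1$ and $s\in I_\sigma\cap[0,\delta_\Gamma]$. In particular, $\cH_{\mathrm{res}}=\cH_U=0$ if $\delta_\Gamma<0$.
\item If $\Lambda$ is porous and not a single point, then $N_{\sigma,\mu}=L^2(B,\sigma_{i\mu})$ for all $\sigma$ and almost all $\mu$.
\end{enumerate}
\end{theorem}
\begin{proof}
We go through the parts of $\hat G$ in the decomposition of Section \ref{abs}. By (\ref{SS}) and Corollary \ref{mult}, the map $f\oplus f'\mapsto\ext_{i\mu}f+J^{-1}\ext_{-i\mu}f'$ is isometric for (\ref{N}) and has dense range in $M_{\sigma,i\mu}$. So $\cH_{ac}$ is the part lying over the representations $\pi^{\ts,-i\mu}$, $\mu\ne0$.

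Let $E_{\sigma,s}\subset M_{\sigma,s}$ be the closure of $r_s\cT^\sigma$. By (\ref{SS}), the map $\alpha\otimes\psi\otimes v\mapsto(s\mapsto\alpha(s)\,r_s\psi\otimes v)$ identifies $\cH_{\mathrm{res}}$ with $\bigoplus_\sigma\int^\oplus E_{\sigma,s}\hat\otimes I^{\ts,s}\,d\nu_\sigma(s)$. By Lemma \ref{supp} and the definition of $r_s$, the orthogonal complement of $E_{\sigma,s}$ consists exactly of the stable elements of $M_{\sigma,s}$. It vanishes outside the countable set $I_\sigma$, so only atoms contribute. These complements, together with the summands of the $\pi^{\ts,0}$ (Lemma \ref{zero}), make up $\cH_U$. What remains is the discrete series, which gives $\cH_{cusp}$.

Let $m(\lambda)\in M_{\sigma,\lambda}$ be a square integrable section with compact support in one of the half-lines. By (\ref{sob}) the integral $\int c^\lambda_{m(\lambda),v}\,d\nu_\sigma$ converges locally uniformly on $G$. Pairing it with compactly supported functions and using (\ref{gk}), we see that it is the function whose transform is $m(\lambda)\otimes v$. By Theorem \ref{cont} the equivalence is therefore given by (\ref{wp1}) and (\ref{wp2}).

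If $\Gamma$ meets the centre trivially, then it acts freely on a non-empty open subset of $\Omega$, and $L^2(B,\sigma_{i\mu})$ is infinite-dimensional. Together with Proposition \ref{ds} this proves 1. Assertion 3 follows from Theorem \ref{por}. In view of Theorem \ref{cont} and Fact \ref{uc}, it remains to show that $U_\pi\ne0$ implies $s\le\delta_\Gamma$. Let $R_g$ denote right translation.

Assume first that $\delta_\Gamma\ge0$. There are no stable distributions for $\sigma=1$, and $\Sigma_1\subset(0,\delta_\Gamma]$. By what we have proved, applied to the trivial twist, the matrix coefficients of $K$-invariant vectors in $L^2(\Gamma\backslash G)$ are therefore bounded by multiples of the spherical function with parameter $\delta_\Gamma$. Let $\{f_j\}$ be an orthonormal basis of a $K$-type in a copy of $I^{\ts,s}$ in $\LG$. The function $f:=(\sum_j|f_j|^2)^{1/2}$ is $K$-invariant. Hence
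$$|(R_gf_j,f_{j'})|\le(R_gf,f)\le C(1+|g|)\,e^{(\delta_\Gamma-\rho)|g|}.$$
Since the leading exponent of $I^{\ts,s}$ is $s-\rho$, we get $s\le\delta_\Gamma$.

Now let $\delta_\Gamma<0$, and choose $\delta'$ with $\max\{\delta_\Gamma,-\rho\}<\delta'<0$. If $F$ is bounded and supported in $\{|x|\le t\}$, then
$$|(R_gF^\Gamma,F^\Gamma)|\le C\sum_{|\gamma|\le|g|+2t}\vol\{x\mid|x|\le t,\ |\gamma^{-1}xg|\le t\}\le C\,e^{(\delta'+\rho)|g|}\,e^{-2\rho|g|}.$$
This positive definite function is square integrable on $G$. By Godement's theorem \cite[13.8.6]{Di} the representation generated by $F^\Gamma$ embeds into $L^2(G)$. The vectors $F^\Gamma$ are dense, so every irreducible subrepresentation of $\LG$ belongs to the discrete series. Thus $\cH_U=0$.
\end{proof}

Let $\tau$ be a finite-dimensional unitary representation of $K$. Taking $K$-invariants in the tensor product with $V_\tau$, we obtain from Theorem \ref{main} the spectral decomposition of $L^2(Y,V_Y(\tau,\vp))=[\LG\otimes V_\tau]^K$ with respect to all locally invariant differential operators. We record the consequence for the Casimir operator, which acts on $\pi^{\sigma,\lambda}$ by $\lambda^2+c(\sigma)$ with a real constant $c(\sigma)$.

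\begin{kor}
Assume that $\Gamma$ meets the centre of $G$ trivially. The Casimir operator on $L^2(Y,V_Y(\tau,\vp))$ is unitarily equivalent to the direct sum of the Casimir operator on $L^2(X,V(\tau))$ and a bounded operator. The spectrum of the latter lies in the union of the intervals $[c(\sigma),c(\sigma)+\delta_\Gamma^2]$, $\sigma\subset\tau_{|M}$. If $\delta_\Gamma<0$, then the second summand is absent.
\end{kor}

We end with three remarks on the form of Theorem \ref{main}.
\begin{itemize}
\item For the groups treated in \cite{BO} the limit set is porous, and $\ext_\lambda$ is meromorphic with finitely many simple poles in $(0,\delta_\Gamma]$. Then $dE_\psi$ is the sum of the residues of $e_\lambda\psi$, placed at these poles, and we recover the decomposition of \cite[Thm.~11.1]{BO}. The finiteness assertions of that theorem use convex-cocompactness, and we have not reproved them.
\item The residual part can be continuous. Let $\Gamma$ be the kernel of a surjection $\Gamma_1\to\Z$, where $\Gamma_1$ is convex-cocompact, non-cocompact, and $\delta_{\Gamma_1}>0$. Then $L^2(\Gamma\backslash G)$ is the integral of the spaces $L^2(\Gamma_1\backslash G,\vp)$ over the characters $\vp$ of $\Z$. Near the trivial character the lowest eigenvalue of the twisted Laplacian is a non-constant analytic function of $\vp$. Hence $\Sigma_1$ contains an interval.
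\item The second family of Eisenstein series cannot be omitted in general. For the group generated by $x\mapsto x+1$ in $PSL(2,\R)$ and $\sigma=1$, $\vp=1$, the scattering matrix annihilates the constant section on $B=\R/\Z$, since the regularized integral of $|x|^{-2\lambda-1}$ over $\R$ vanishes. This also explains the exclusion of one-point limit sets in Theorem \ref{por}. By Corollary \ref{mult}, $S_{\sigma,i\mu}$ is unitary exactly when neither $M_{\sigma,i\mu}$ nor $M_{\sigma^w,-i\mu}$ contains a non-zero element supported on $\Lambda$. We do not know a geometric condition which is both necessary and sufficient for this.
\end{itemize}

\end{document}
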